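\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Det}{\mathfrak{Det}\,}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\cc}{curl\,curl}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Flexibility with optimal regularity]{The Monge-Amp\`ere system in dimension two: flexibility with optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
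We show that the two-dimensional Monge-Amp\`ere system is flexible in every codimension $k\geq2$, with optimal regularity exponents. For its weak form with datum in $\C^\beta$, subsolutions are uniform limits of solutions of class $\C^{1,\beta/2}$ when $\beta<2$, and of class $\C^\beta$ when $\beta>2$ is not an integer. Smooth or analytic data give smooth or analytic solutions. For a bounded right hand side, solutions in $W^{2,p}$ are uniformly dense for every $p<\infty$. Earlier flexibility theorems for this system stopped below $\C^{1,1}$. The main tool is a spiral whose phase is constant along parabolas, at which the system becomes elliptic.
\end{abstract}
\maketitle

\section{Introduction}

Let $\omega\subset\R^2$ be open and bounded. We study the Monge-Amp\`ere system in codimension $k$:
\begin{equation}\label{MA}
\Det\nabla^2v\doteq\langle\partial_{11}v,\partial_{22}v\rangle-|\partial_{12}v|^2=f,\qquad v:\omega\to\R^k,
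\end{equation}
and its weak form, the von K\'arm\'an system:
\begin{equation}\label{VK}
\Q(v)+\sym\nabla w=A,\qquad \Q(v)\doteq\tfrac12(\nabla v)^T\nabla v,\qquad w:\omega\to\R^2.
\end{equation}
They are linked by $\Det\nabla^2v=-\cc\Q(v)$ and $f=-\cc A$. System \eqref{VK} is the leading order of the isometric immersion equations for the metrics $\Id_2+2\epsilon^2A$ and the maps $(\mathrm{id}_2+\epsilon^2w,\epsilon v)$.

Flexibility means that every subsolution of \eqref{VK} is a uniform limit of solutions. For $k=1$ it was proved in $\C^{1,\alpha}$ with $\alpha$ below $1/7$, $1/5$ and $1/3$ in \cite{LP}, \cite{CS} and \cite{CHI}, respectively. Lewicka introduced the system for general $k$ in \cite{L1}, and reached all $\alpha<1$ for $k\geq4$ in \cite{L2}. For $k=3$ and $A\in\C^\beta$, Inauen and Lewicka \cite[Theorem 1.1]{IL1} obtained the range $\alpha<\min\{\beta/2,1-1/\sqrt5\}$. The best result known to us is:
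\begin{equation}\label{old}
\alpha<\min\{\beta/2,1\}\qquad\mbox{for all }k\geq2.
\end{equation}
It was proved in \cite{IL2} and extended to higher dimensions in \cite{CHIL}; see also the account in \cite{IL3}.

The range \eqref{old} omits its endpoint. It also gives no second derivatives, however regular $A$ may be. We remove both limitations. Below, $\C^\beta$ stands for $\C^{m,\gamma}$ with $\beta=m+\gamma$ and $\gamma\in(0,1]$. Data on $\bar\omega$ are understood as restrictions of fields that have the stated regularity locally on $\R^2$.

\begin{theorem}\label{main}
Let $k\geq2$, and let $v\in\C^1(\bar\omega,\R^k)$, $w\in\C^1(\bar\omega,\R^2)$ and $A\in\C^0(\bar\omega,\R^{2\times2}_{\sym})$ satisfy:
\begin{equation}\label{sub}
A>\Q(v)+\sym\nabla w\quad\mbox{on }\bar\omega.
\end{equation}
In each of the cases below and for every $\epsilon>0$, there is a solution $(\tilde v,\tilde w)$ of \eqref{VK} in a neighbourhood of $\bar\omega$, with $|\tilde v-v|+|\tilde w-w|\leq\epsilon$ on $\bar\omega$ and with the indicated regularity.
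\begin{itemize}
\item[(i)] If $A\in\C^\beta$ with $0<\beta<2$, then $\tilde v,\tilde w\in\C^{1,\beta/2}$.
\item[(ii)] If $\cc A\in L^\infty$ and $p\in(2,\infty)$ is given, then $\tilde v\in W^{2,p}$ and $\tilde w\in W^{1,p}$. When $A\in\C^{1,1}$, also $\tilde w\in W^{2,p}$.
\item[(iii)] If $A\in\C^\beta$ with a non-integer $\beta>2$, then $\tilde v,\tilde w\in\C^\beta$. If $A$ is smooth, or real analytic near $\bar\omega$, then so are $\tilde v,\tilde w$.
\end{itemize}
\end{theorem}

For \eqref{MA}, the very weak solutions of \cite[Corollary 1.2]{IL1} are replaced by strong ones.

\begin{corollary}\label{cor}
Let $k\geq2$, $f\in L^\infty(\omega)$ and $p\in(2,\infty)$. Every $v\in\C^0(\bar\omega,\R^k)$ is a uniform limit of maps in $W^{2,p}(\omega,\R^k)$ that solve \eqref{MA} almost everywhere. On any open subset of $\omega$ where $f$ is locally $\C^{m,\gamma}$ with $m\geq0$ and $0<\gamma<1$, or smooth, or analytic, these maps are locally $\C^{m+2,\gamma}$, smooth, or analytic, respectively.
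\end{corollary}

The exponents and the codimension are optimal.

\begin{proposition}\label{sharp}
For every $k$, the exponents $\beta/2$ in (i) and $\beta$ in (iii) cannot be increased, and (ii) fails with $p=\infty$. Assertion (iii) fails for $k=1$.
\end{proposition}

Two borderline questions are not settled here. For an integer $\beta\geq3$ we obtain each exponent below $\beta$, but not $\beta$ itself. In (ii), the solution depends on $p$.

\subsection{Earlier methods}
The proofs of \eqref{old} write the defect $\D=A-\Q(v)-\sym\nabla w$ as a sum of primitive defects $a^2\eta\otimes\eta$ with constant directions $\eta$. Each is cancelled, up to a smaller error, by a corrugation with phase $\langle\eta,x\rangle$. This is repeated infinitely often, and the Hessians blow up along the way.

For isometric immersions in large codimension, the range $\alpha<\beta/2$ is due to K\"all\'en \cite{Kal} and the class $\C^\beta$, $\beta>2$, to Jacobowitz \cite{Jac}. Smooth isometric immersions of surfaces in low codimension were constructed by Gromov \cite{Gro}, who added primitive metrics exactly by bending along families of curves. Closed surfaces in $\R^4$ were treated recently in \cite{OAI}. The smooth case of Theorem \ref{main} is related to these results, and we follow Gromov in adding one primitive defect at a time.

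\subsection{The approach of this paper}
Assertions (ii) and (iii) need only finitely many steps. We replace the linear phase by $x_2+x_1^2/2$, and work in the coordinates $y=\Pi(x)\doteq(x_1,x_2+x_1^2/2)$. There, the operators $\nabla^2$, $\Det\nabla^2$ and $\cc$ become:
\begin{equation}\label{ops}
\begin{gathered}
\cH u=\nabla^2u+(\partial_2u)\,e_1\otimes e_1,\qquad
\M(u)=\langle\partial_{11}u+\partial_2u,\partial_{22}u\rangle-|\partial_{12}u|^2,\\
\K(E)=\partial_{22}E_{11}-2\partial_{12}E_{12}+(\partial_{11}-\partial_2)E_{22}.
\end{gathered}
\end{equation}
Their coefficients are constant, so we may pose the problem on a torus. The following exact step is our main technical result.

\begin{theorem}\label{step}
Let $\T=\R^2/(2\pi\ell\mathbb Z)^2$ with $\ell\in\mathbb N$. Let $v\in\C^\infty(\T,\R^2)$, and let $\rho\in\C^0(\T)$ be positive and such that:
$$f\doteq\M(v)-(\partial_{11}-\partial_2)\rho\in L^\infty(\T).$$
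For every $p\in[8,\infty)$ there is a sequence $V_j\in W^{2,p}(\T,\R^2)$ such that:
\begin{itemize}
\item[(a)] $\M(V_j)=f$ almost everywhere;
\item[(b)] $V_j\to v$ uniformly, and $\Q(V_j)\rightharpoonup\Q(v)+\rho\,e_2\otimes e_2$ weakly-$*$ in $L^\infty$;
\item[(c)] $V_j$ is locally $\C^{m+2,\gamma}$ on each open set where $f$ is locally $\C^{m,\gamma}$, for $m\geq0$ and $0<\gamma<1$. It is analytic on each open set where $v$ and $f$ are analytic.
\end{itemize}
\end{theorem}

We first add to $v$ a variant of Nash's spiral \cite{Nash}. Because the level sets of the phase are curved, the spiral changes the entry $\cH_{11}$ at leading order. We let this entry run around a circle. The entries $\cH_{11}$ and $\cH_{22}$ are then nonzero and almost orthogonal, so a suitable component of the Hessian is positive definite. Perturbing that component gives a scalar elliptic equation of Monge-Amp\`ere type, whatever the sign of $f$. After a parabolic rescaling, we solve it with bounds that are uniform in the frequency.

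For (i) we rearrange the corrugation scheme of \cite{IL2,CHIL}, so that it runs with frequencies in geometric progression and preserves an anisotropic bound on the Hessian.

\subsection{Organization of the paper}
Section \ref{s2} contains the auxiliary estimates, and Section \ref{s3} proves Theorem \ref{step}. Assertions (ii), (iii), Corollary \ref{cor} and Proposition \ref{sharp} are proved in Section \ref{s4}. Sections \ref{s5} and \ref{s6} prove (i).

\subsection{Notation}
We write $\|\cdot\|_m$ and $\|\cdot\|_{m,\gamma}$ for the norms in $\C^m$ and $\C^{m,\gamma}$, and $D_r(y)$ for the open disc of radius $r$ about $y$, with $D_r=D_r(0)$. For vector fields $\varphi,u$ we put $\langle\varphi,\nabla^2u\rangle=\sum_i\varphi^i\nabla^2u^i$, and likewise for $\cH u$. Functions on a torus are identified with periodic functions on $\R^2$.

\section{Preparatory statements}\label{s2}

We will often use the identity:
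\begin{equation}\label{expand}
\Q(u+\varphi)=\Q(u)+\Q(\varphi)-\langle\varphi,\nabla^2u\rangle+\sym\nabla\big((\nabla u)^T\varphi\big).
\end{equation}
The first lemma is classical.

\begin{lemma}\label{korn}
Let $\Omega$ be a disc and $p\in(2,\infty)$.
\begin{itemize}
\item[(i)] Every $R\in L^p(\Omega,\R^{2\times2}_{\sym})$ with $\cc R=0$ equals $\sym\nabla\Psi(R)$, where $\Psi$ is a bounded linear map into $W^{1,p}(\Omega,\R^2)$. In particular, $\Psi$ is compact into $\C^0(\bar\Omega,\R^2)$.
\item[(ii)] If $\sym\nabla w$ is locally of class $W^{1,p}$, or $\C^{m,\gamma}$ with $0<\gamma<1$, or analytic, then so is $\nabla w$.
\end{itemize}
\end{lemma}

Part (i) combines Saint-Venant's compatibility theorem with Korn's inequality. Part (ii) follows from $\partial_{ij}w^l=\partial_iR_{jl}+\partial_jR_{il}-\partial_lR_{ij}$, where $R=\sym\nabla w$, together with the Schauder estimate for $\Delta w$ when $m=0$.

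For a diffeomorphism $\Phi$ and a matrix field $E$, write $\Phi^*E=(\nabla\Phi)^T(E\circ\Phi)\nabla\Phi$.

\begin{lemma}\label{coords}
We have:
$$\nabla^2(u\circ\Pi)=\Pi^*\cH u,\qquad\Det\nabla^2(u\circ\Pi)=\M(u)\circ\Pi,\qquad\cc\Pi^*E=\K(E)\circ\Pi.$$
Moreover, for $u,\varphi\in W^{2,2}_{loc}$:
\begin{equation}\label{polar}
\M(\varphi)=-\K(\Q(\varphi)),\qquad\M(u+\varphi)=\M(u)+\K\big(\langle\varphi,\cH u\rangle-\Q(\varphi)\big).
\end{equation}
\end{lemma}
\begin{proof}
We have $\det\nabla\Pi=1$, $\partial_{x_1}=\partial_{y_1}+y_1\partial_{y_2}$ and $\partial_{x_2}=\partial_{y_2}$. The entries of $\Pi^*E$ are $E_{11}+2y_1E_{12}+y_1^2E_{22}$, $E_{12}+y_1E_{22}$ and $E_{22}$. Substitution gives the first three formulas. Then \eqref{polar} follows from $\Det\nabla^2=-\cc\Q$ and \eqref{expand}.
\end{proof}

The model operator in Section \ref{s3} is $\cL\zeta\doteq\K(\zeta\,\Id_2)=\Delta\zeta-\partial_2\zeta$. We need estimates for it that do not deteriorate on large tori.

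\begin{lemma}\label{linear}
\begin{itemize}
\item[(i)] Let $\zeta$ and $N$ be smooth on a rectangular torus, with $\cL\zeta=\K(N)$ and with $\zeta$ of mean zero. Then $\|\zeta\|_0\leq C\|N\|_{0,1/2}$, where $C$ is independent of the periods.
\item[(ii)] Let $\kappa\geq0$ and let $g\in L^2(\T)$ have mean zero. The mean zero solution of $(\partial_{11}+\kappa\partial_{22}-\partial_2)h=g$ is continuous and $\|h\|_0\leq C\|g\|_{L^2}$, where $C$ depends only on $\ell$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Write $\K(N)=\cL N_{22}+\partial_2\dv X$, with $X=(-2N_{12},N_{11}-N_{22})$. The semigroup $S_\tau=e^{\tau\cL}$ is the heat semigroup followed by a translation. The function $\zeta-N_{22}$, with its mean subtracted, equals $-\int_0^\infty S_\tau\partial_2\dv X\,\mathrm d\tau$. Since $\partial_2S_\tau=\Delta S_\tau-\partial_\tau S_\tau$, the integral is:
$$\int_0^1S_\tau\partial_2\dv X\,\mathrm d\tau+S_1\dv X+\int_1^\infty\Delta S_\tau\dv X\,\mathrm d\tau.$$
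The heat kernel on $\R^2$ gives $\|\nabla^2S_\tau X\|_0\leq C\tau^{-3/4}\|X\|_{0,1/2}$ and $\|\nabla^mS_\tau X\|_0\leq C\tau^{-m/2}\|X\|_0$ for $m=1,3$. These bound the three terms.

(ii) At the frequency $(j,l)/\ell$, the symbol has modulus at least $c(j^2+|l|)$, with $c>0$ depending only on $\ell$. Since $\sum_{(j,l)\neq0}(j^2+|l|)^{-2}<\infty$, the claim follows from the Cauchy-Schwarz inequality.
\end{proof}

The last lemma is a planar version of Caffarelli's $W^{2,p}$ estimate \cite{Caf}, for a matrix field that is only close to a Hessian. It uses the classical mixed gradient coordinates. For their role in Hessian estimates see \cite[Section 5.2]{DF} and \cite{LYYZ}.

\begin{lemma}\label{hess}
For every $p\in[4,\infty)$ there are $\varepsilon_0,C>0$ with the following property. Let the function $\xi$ and the symmetric matrix field $G$ be smooth on $\bar D_3$. Assume that $M=\Id_2+\nabla^2\xi+G$ is positive definite and that:
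$$\|\xi\|_1+\|G\|_1+\|\det M-1\|_0\leq\varepsilon\leq\varepsilon_0.$$
Then:
\begin{itemize}
\item[(i)] $\|M-\Id_2\|_{L^p(D_1)}\leq C\varepsilon$.
\item[(ii)] For $\gamma,r\in(0,1)$, the $\C^{0,\gamma}(D_{r/2})$ norm of $M$ is bounded in terms of $p,\gamma,r$, $\|G\|_{\C^{1,\gamma}(D_r)}$ and $\|\det M\|_{\C^{0,\gamma}(D_r)}$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf 1. (A linear equation)} On $[-2,2]^2$ define:
$$P=x_1+\partial_1\xi+\int_0^{x_1}G_{11}(\tau,x_2)\,\mathrm d\tau,\qquad S=x_2+\partial_2\xi+\int_0^{x_2}G_{22}(x_1,\tau)\,\mathrm d\tau.$$
Then $\nabla P=(M_{11},M_{12}+c_1)$ and $\nabla S=(M_{12}+c_2,M_{22})$, where:
$$c_1=\int_0^{x_1}\partial_2G_{11}-G_{12},\qquad c_2=\int_0^{x_2}\partial_1G_{22}-G_{12},\qquad|c_1|+|c_2|\leq C\varepsilon.$$
As $M_{11}>0$, the map $\Phi(x)=(P(x),x_2)$ is a diffeomorphism onto its image. It moves points by at most $C\varepsilon$. For small $\varepsilon_0$, its image therefore contains $[-\frac74,\frac74]^2$, and $\Phi(D_1)\subset[-\frac54,\frac54]^2$.

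Write $\Phi^{-1}(z)=(X(z),z_2)$ and $T=S\circ\Phi^{-1}$. With $M$ and $c_i$ evaluated at $\Phi^{-1}(z)$, the chain rule gives:
\begin{gather*}
\partial_1X=1/M_{11},\qquad\partial_2X=-(M_{12}+c_1)/M_{11},\\
\partial_1T=(c_2-c_1)\partial_1X-\partial_2X,\qquad\partial_2T=(\det M+c_1^2)\partial_1X+(c_1+c_2)\partial_2X.
\end{gather*}
Equality of the mixed derivatives of $T$ yields:
\begin{equation}\label{divX}
\dv(\mathbb A\nabla X)=0,\qquad\mathbb A=\begin{pmatrix}\det M+c_1^2&c_1+c_2\\c_1-c_2&1\end{pmatrix},\qquad|\mathbb A-\Id_2|\leq C\varepsilon.
\end{equation}
The function $u=X-z_1$ is bounded by $C\varepsilon$ and solves $\dv(\mathbb A\nabla u)=\dv((\Id_2-\mathbb A)e_1)$. The interior $W^{1,q}$ estimate holds for such an equation when $\|\mathbb A-\Id_2\|_0$ is small in terms of $q$, see \cite{Mey}. Hence:
\begin{equation}\label{meyers}
\|\nabla X-e_1\|_{L^q([-3/2,3/2]^2)}\leq C\varepsilon\qquad\mbox{for }q=p,\ p+2.
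\end{equation}

{\bf 2. (Averaging over directions)} Put $m_e=\langle Me,e\rangle$ for a unit vector $e$. We change variables in \eqref{meyers}, using $\mathrm dz=M_{11}\,\mathrm dx$, and repeat the argument in rotated coordinates. Integration in $e$ gives:
$$\int_{D_1}I_q(M)\,\mathrm dx\leq C\varepsilon^q,\qquad I_q(M)\doteq\int_{\mathbb S^1}|1-m_e|^qm_e^{1-q}\,\mathrm de.$$
Let $\Lambda$ be the larger eigenvalue of $M$. If $\Lambda\leq10$, then $I_p(M)\geq c|M-\Id_2|^p$ by equivalence of norms on $\R^{2\times2}_{\sym}$. If $\Lambda>10$, the other eigenvalue is at most $2/\Lambda$. Then $m_e\leq3/\Lambda$ for all $e$ within the angle $1/\Lambda$ of its eigenvector, so $I_{p+2}(M)\geq c\Lambda^p$. This proves (i).

{\bf 3. (The H\"older bound)} By \eqref{meyers}, $X$ is bounded in $\C^{0,1/2}$. For $x\in D_{r/2}$, the map $\Phi^{-1}$ thus sends the disc $D_{cr^2}(\Phi(x))$ into $D_r$, and $\mathbb A$ is bounded in $\C^{0,\gamma/2}$ on this disc. The Schauder estimate \cite[Theorem 8.32]{GT} for \eqref{divX} bounds $\nabla X$ on a smaller disc. There $\mathbb A$ is bounded in $\C^{0,\gamma}$, and a second application bounds $\nabla X$ in $\C^{0,\gamma}$ near $\Phi(x)$.

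In particular $m_e\geq c$ on $D_{r/2}$ for all $e$. Since $\det M\leq2$, the field $M$ is bounded and $\Phi$ is Lipschitz on $D_{r/2}$. Now (ii) follows from $M_{11}=1/(\partial_1X\circ\Phi)$ and its rotated versions.
\end{proof}

\section{The parabolic spiral and a proof of Theorem \ref{step}}\label{s3}

{\bf 1. (The parameters)} Denote the coordinates on $\T$ by $(s,t)$ and fix a small $\delta>0$. Let $\rho_1$ be a Fej\'er mean of $\rho$ of high order. It is a trigonometric polynomial with values in $[\min\rho,\max\rho]$, and we may require:
\begin{equation}\label{g}
\|\rho_1-\rho\|_0\leq\delta,\qquad\|g\|_{L^2(\T)}\leq\delta^2,\quad\mbox{where }g\doteq(\partial_{ss}-\partial_t)(\rho_1-\rho)\in L^\infty.
\end{equation}
For a large integer $\lambda$ we use the coordinates $y=(\lambda^{1/2}s,\lambda t)$, which range over a rectangular torus $\T_\lambda$. In steps 2--6, the operators $\nabla,\Q,\cH,\M,\K,\cL$ and the norms refer to $y$. Writing $\M_0$ for the operator $\M$ in $(s,t)$, we have:
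\begin{equation}\label{scale}
\M(\lambda u)=\lambda^{-1}\M_0(u),\qquad\partial_{11}-\partial_2=\lambda^{-1}(\partial_{ss}-\partial_t),\qquad\partial_{22}=\lambda^{-2}\partial_{tt}.
\end{equation}

The symbol $o(1)$ denotes a smooth field whose norm in each $\C^m(\T_\lambda)$ tends to zero as $\lambda\to\infty$, with $\delta$ and $\rho_1$ fixed. The constants $c,C>0$ depend only on $v,\rho,\ell,p$. All estimates hold for $\delta$ small in terms of these data, and for $\lambda$ large in terms of $\delta$ and $\rho_1$ as well.

\smallskip
{\bf 2. (The spiral)} Identify the target $\R^2$ with $\mathbb C$ and set:
\begin{gather*}
B=\partial_{ss}v+\partial_tv,\qquad R=(|B|^2+2\rho_1)^{1/2},\qquad b=B/R,\\
Y(s,t,\tau)=R\,\frac{e^{i\tau}+b}{1+\bar be^{i\tau}},\qquad Z(s,t,\tau)=\int_0^\tau\big(Y(s,t,\tau')-B\big)\,\mathrm d\tau'.
\end{gather*}
Here $|b|\leq1-c$. By the mean value property, the mean of $Y$ in $\tau$ is $Rb=B$. So $Z$ is $2\pi$-periodic in $\tau$. Denoting $\partial_\tau$ by a prime, we get from $|Y|=R$:
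\begin{equation}\label{loop}
\langle Y,Y'\rangle=0,\qquad\tfrac12|Z'|^2+\langle B,Z'\rangle=\rho_1.
\end{equation}
Also $|Y'|=R(1-|b|^2)/|1+\bar be^{i\tau}|^2\geq c$. Define:
$$n=\frac Y{|Y|^2}+\frac{Y'}{|Y'|^2},\qquad\mbox{so that}\quad\langle n,Y\rangle=\langle n,Y'\rangle=1.$$
From now on these functions are evaluated at $\tau=y_2$. They are then defined on $\T_\lambda$.

Put $U=\lambda v+Z$. Every $y$-derivative that falls on the variables $(s,t)$ produces a negative power of $\lambda$. Therefore $\cH(\lambda v)=\mathrm{diag}(B,0)+o(1)$, $\cH Z=\mathrm{diag}(Z',Z'')+o(1)$ and:
\begin{equation}\label{model}
\cH U=\mathrm{diag}(Y,Y')+o(1),\qquad F\doteq\langle n,\cH U\rangle-\Id_2=o(1).
\end{equation}
Moreover $|n|\geq c$ and $\|n\|_4+\|Z\|_2+\|\cH U\|_2\leq C$.

Let $q=\langle B,Z\rangle$. By \eqref{loop}:
$$\langle Z,\cH(\lambda v)\rangle-\Q(Z)=\begin{pmatrix}q&\frac12\partial_1q\\\frac12\partial_1q&\partial_2q\end{pmatrix}-\rho_1\,e_2\otimes e_2+E,\qquad E=o(1).$$
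The operator $\K$ annihilates the first matrix on the right. Hence \eqref{polar} and \eqref{scale} give:
\begin{equation}\label{approx}
\M(U)=\lambda^{-1}(f-g)+\K(E).
\end{equation}
We take $\lambda$ so large that $\|E\|_2+\|F\|_2+\lambda^{-1}\|g\|_{L^\infty}\leq\delta^2$.

\smallskip
{\bf 3. (The scalar equation)} Let $\hat g$ be any mollification of $g$ by a nonnegative kernel. It has mean zero, and its $L^2$ and $L^\infty$ norms do not exceed those of $g$. For $\theta\in[0,1]$ consider the following equation for a function $\zeta$ on $\T_\lambda$:
\begin{equation}\label{eq}
\M(U+\zeta n)=\M(U)+\theta\big(\lambda^{-1}\hat g-\K(E)\big).
\end{equation}
By \eqref{polar} and \eqref{model}, it is equivalent to:
\begin{equation}\label{eq2}
\cL\zeta=\theta\lambda^{-1}\hat g+\K(N),\qquad N=\Q(\zeta n)-\zeta F-\theta E.
\end{equation}
We call a solution \emph{admissible} if it is smooth, has mean zero, and satisfies:
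$$\|\zeta\|_1\leq\delta,\qquad S\doteq\langle n,\cH(U+\zeta n)\rangle>0.$$
At $\theta=0$ the solution $\zeta=0$ is admissible. In steps 4 and 5, $\zeta$ is any admissible solution.

\smallskip
{\bf 4. (The Hessian bound)} We claim that:
\begin{equation}\label{W2p}
\|\nabla^2\zeta\|_{L^p(D_2(y))}\leq C\delta^{1/2}\qquad\mbox{for all }y.
\end{equation}
Fix a point $y^0$ and introduce coordinates $x$ by $y=y^0+\Pi(x)$. By Lemma \ref{coords}, $\M$ becomes $\Det\nabla_x^2$. Write $\nu=n/|n|$ and $\xi=|n|\zeta$. Since $\langle\nu,\partial_i\nu\rangle=0$, the components of $\nabla_x^2(U+\xi\nu)$ along $\nu$ and $\nu^\perp$ are:
\begin{align*}
M&=\langle\nu,\nabla_x^2U\rangle+\nabla_x^2\xi+\xi\langle\nu,\nabla_x^2\nu\rangle,\\
M^\perp&=\langle\nu^\perp,\nabla_x^2U\rangle+2\sym\big(\nabla_x\xi\otimes\langle\nu^\perp,\nabla_x\nu\rangle\big)+\xi\langle\nu^\perp,\nabla_x^2\nu\rangle.
\end{align*}
The matrix $M$ is congruent to $S/|n|$, so it is positive definite. Let $M_0$ and $M_0^\perp$ denote the same fields with $\xi=0$. Equation \eqref{eq} reads:
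\begin{equation}\label{local}
\det M=\det M_0+(\det M_0^\perp-\det M^\perp)+\theta\big(\lambda^{-1}\hat g-\K(E)\big).
\end{equation}
The right hand side contains no second derivatives of $\xi$. In particular $|\det M-\det M_0|\leq C\delta$ for $|x|\leq1$.

Set $r=\delta^{1/2}$ and $n_0=|n(y^0)|$, so that $n_0M_0(0)=\Id_2+F(y^0)$. On $\bar D_3$ we have $\hat M(x)\doteq n_0M(rx)=\Id_2+\nabla^2\hat\xi+G$, where:
$$\hat\xi(x)=n_0\frac{\xi(rx)-\xi(0)}{r^2},\qquad G(x)=n_0\big(M_0+\xi\langle\nu,\nabla_x^2\nu\rangle\big)(rx)-\Id_2.$$
These fields satisfy $\|\hat\xi\|_1+\|G\|_1+\|\det\hat M-1\|_0\leq Cr$. Lemma \ref{hess} (i) gives $\|\nabla^2\hat\xi\|_{L^p(D_1)}\leq Cr$. Passing from $\xi$ to $\zeta$ and from $x$ to $y$ adds only terms bounded by $C\delta$. Thus the mean of $|\nabla^2\zeta|^p$ over $D_{r/2}(y^0)$ is at most $Cr^p$. Since $y^0$ is arbitrary, a covering gives \eqref{W2p}.

\smallskip
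{\bf 5. (Improving the $\C^1$ bound)} In \eqref{eq2} we have $\K(\Q(\zeta n))=-\M(\zeta n)$. Consequently $|\cL\zeta|\leq C(|\nabla^2\zeta|^2+\delta^2)$. As $p\geq8$, \eqref{W2p} yields $\|\cL\zeta\|_{L^4(D_2(y))}\leq C\delta$. The interior $W^{2,4}$ estimate for $\cL$ and Morrey's inequality give:
\begin{equation}\label{C1half}
\|\zeta\|_{1,1/2}\leq C\delta,\qquad\mbox{hence}\qquad\|N\|_{0,1/2}\leq C\delta^2.
\end{equation}
Split $\zeta$ into the mean zero solutions corresponding to the two terms on the right of \eqref{eq2}. By \eqref{scale}, the first solves $(\partial_{ss}+\lambda^{-1}\partial_{tt}-\partial_t)h=\theta\hat g$ on $\T$. It is controlled by Lemma \ref{linear} (ii) and \eqref{g}. The second is controlled by Lemma \ref{linear} (i). We obtain $\|\zeta\|_0\leq C\delta^2$. Interpolation with \eqref{C1half} then gives, for small $\delta$:
\begin{equation}\label{gain}
\|\zeta\|_1\leq C\|\zeta\|_0^{1/3}\|\zeta\|_{1,1/2}^{2/3}\leq C\delta^{4/3}\leq\delta/2.
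\end{equation}

{\bf 6. (The method of continuity)} Equation \eqref{eq} is elliptic wherever $S>0$. We use the standard fact that a $\C^{2,\gamma}$ solution of a smooth elliptic equation with right hand side in $\C^{m,\gamma}$ is locally $\C^{m+2,\gamma}$, see \cite[Lemma 17.16]{GT}. Let $\Theta\subset[0,1]$ be the set of those $\theta$ for which an admissible solution exists.

\emph{$\Theta$ is closed.} By \eqref{C1half} and \eqref{local}, the field $G$ of step 4 is bounded in $\C^{1,1/2}$ and $\det\hat M$ in $\C^{0,1/2}$. The bounds may now depend on $\hat g$, but not on $\theta$. Lemma \ref{hess} (ii) bounds $\zeta$ in $\C^{2,1/2}$. Since $\det M\geq c$, the matrices $S$ are uniformly positive definite. So limits of admissible solutions are admissible.

\emph{$\Theta$ is open.} By \eqref{polar}, the map $\zeta\mapsto\M(U+\zeta n)$ sends $\C^{2,1/2}$ to the mean zero functions in $\C^{0,1/2}$. Its derivative at an admissible solution is the elliptic operator $Th=\K(hS)$, which has index zero. Its adjoint is:
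$$T^*u=S_{11}\partial_{22}u-2S_{12}\partial_{12}u+S_{22}(\partial_{11}u+\partial_2u).$$
By the strong maximum principle, $\ker T^*$ consists of the constants. So $T$ maps onto the mean zero functions, and $\ker T$ is one-dimensional. Its generator has nonzero mean. Otherwise $T^*u=1$ would be solvable, which is impossible at a maximum of $u$. Hence $T$ is an isomorphism between the two spaces of mean zero functions. The implicit function theorem and \eqref{gain} show that $\Theta$ is open. Therefore $1\in\Theta$.

\smallskip
{\bf 7. (Conclusion)} Take $\theta=1$ and let the mollifications $\hat g$ tend to $g$. By \eqref{W2p}, a subsequence of the solutions converges in $\C^1$ and weakly in $W^{2,p}$. The limit $\zeta$ satisfies $\|\zeta\|_1\leq\delta$ and solves \eqref{eq2} with $g$ in place of $\hat g$. By \eqref{approx}, $\M(U+\zeta n)=\lambda^{-1}f$. In view of \eqref{scale}, assertion (a) holds for:
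$$V=v+\varphi,\qquad\varphi=\lambda^{-1}(Z+\zeta n).$$

Suppose that $f$ is locally $\C^{0,\gamma}$ on an open set. So is $g$, and the functions $\hat g$ obey uniform local bounds there. Apply Lemma \ref{hess} (ii) as in step 6, with the exponent $\min\{\gamma,1/2\}$. It bounds the approximate solutions locally in $\C^2$. A second application, with the exponent $\gamma$, bounds them locally in $\C^{2,\gamma}$. Thus $\zeta$ is locally $\C^{2,\gamma}$ with $S>0$, and higher regularity follows as in step 6. Where $v$ is analytic, so are $U$ and $n$. Smooth solutions of analytic elliptic equations are analytic \cite{Mor}. This proves (c).

Finally, $|\varphi|\leq C/\lambda$, $|\partial_s\varphi|\leq C\lambda^{-1/2}$ and $|\partial_t\varphi-Z'|\leq C\delta$. In the coordinates $(s,t)$, \eqref{loop} and \eqref{g} give:
$$\big|\Q(\varphi)-(\rho-\langle B,\partial_t\varphi\rangle)\,e_2\otimes e_2\big|\leq C\delta.$$
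Let $\delta\to0$, with $\lambda\to\infty$ chosen accordingly. Then $\varphi\to0$ uniformly and $\nabla\varphi$ stays bounded, so $\nabla\varphi\rightharpoonup0$ weakly-$*$. This proves (b). \qed

\section{Finitely many steps and a proof of Theorem \ref{main} (ii), (iii)}\label{s4}

{\bf 1. (Reductions)} In both cases $\cc A$ is locally bounded. We may take $p\geq8$. Fix an open disc $\Omega\supset\bar\omega$. By $\C^1$ approximation we may assume that $v$ and $w$ are polynomials. We keep $v^3,\ldots,v^k$ fixed and subtract their contribution from $A$, which reduces the problem to $k=2$. We then add to $A$ a smooth nonnegative multiple of $\Id_2$ that vanishes near $\bar\omega$. This lets us assume that $\D=A-\Q(v)-\sym\nabla w$ is positive definite on $\bar\Omega$.

\smallskip
{\bf 2. (Decomposing the defect)} Every positive definite matrix lies in the interior of a convex cone generated by three matrices of the form $\eta\otimes\eta$. By compactness, there are nonzero vectors $\eta_1,\ldots,\eta_J$ such that $\D(\bar\Omega)$ lies in the interior of the cone generated by the $\eta_j\otimes\eta_j$. For a small $\kappa>0$ put:
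$$\Pi_j(x)=\Pi\big(\kappa\langle\eta_j^\perp,x\rangle,\langle\eta_j,x\rangle\big),\qquad T_j=\Pi_j^*(e_2\otimes e_2)=\eta_j\otimes\eta_j+O(\kappa^2).$$
The Jacobian $d_j=\det\nabla\Pi_j$ is a nonzero constant. Lemma \ref{coords} gives $\cc\Pi_j^*E=d_j^2\,\K(E)\circ\Pi_j$.

Fix $\kappa$ so small that, for all $(x,H)$ in a compact neighbourhood of the graph of $\D$ over $\bar\Omega$, the matrix $H$ is interior to the cone generated by the $T_j(x)$. For such $(x,H)$ consider the function:
$$\R^{2\times2}_{\sym}\ni\Lambda\mapsto\sum_je^{\Lambda:T_j(x)}-\Lambda:H.$$
The $T_j(x)$ span $\R^{2\times2}_{\sym}$, and $H$ is a combination of them with all coefficients positive. So this function is coercive and has a positive definite Hessian. Its minimizer is therefore analytic in $(x,H)$. Setting $\varrho_j=e^{\Lambda:T_j}$ at the minimizer, we get:
$$H=\sum_j\varrho_j(x,H)\,T_j(x),\qquad\varrho_j\mbox{ analytic},\quad\varrho_j\geq3c_0>0.$$

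Cut $A$ off outside a neighbourhood of $\bar\Omega$, and let $A_0$ be its convolution with a narrow Gaussian. Then $A_0$ is analytic. For $E=A-A_0$, the number
$$\epsilon'=\|E\|_{\C^0(\bar\Omega)}+\|\cc E\|_{L^2(\Omega)}$$
can be made as small as we wish. In particular, on $\bar\Omega$:
\begin{equation}\label{deco}
\D=\sum_{j=1}^J\rho_jT_j+E,\qquad\rho_j\mbox{ analytic near }\bar\Omega,\quad\rho_j\geq3c_0.
\end{equation}

{\bf 3. (Absorbing the rough part)} Fix $\ell$ such that all $\Pi_j(\bar\Omega)$ lie in the open square $(-\pi\ell,\pi\ell)^2$. Let $g$ be the function on $\T$ that equals $d_J^{-2}(\cc E)\circ\Pi_J^{-1}$ on $\Pi_J(\Omega)$, is constant elsewhere, and has mean zero. It is bounded. By Lemma \ref{linear} (ii), there is a continuous $h$ with:
$$(\partial_{11}-\partial_2)h=g,\qquad\|h\|_0\leq C\epsilon'.$$
The field $E-(h\circ\Pi_J)T_J$ is annihilated by $\cc$ in $\Omega$. Lemma \ref{korn} (i) gives:
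\begin{equation}\label{rough}
E=(h\circ\Pi_J)T_J+\sym\nabla\psi_0,\qquad\|\psi_0\|_0\leq C\epsilon'.
\end{equation}
The constants here do not depend on $A_0$. We fix $A_0$ so that $\|h\|_0\leq c_0$ and $\psi_0$ is as small as required.

\smallskip
{\bf 4. (Adding the primitive defects)} Extend $\rho_j\circ\Pi_j^{-1}$ from $\Pi_j(\bar\Omega)$ to a smooth function $\hat\rho_j\geq2c_0$ on $\T$. Then replace $\hat\rho_J$ by $\hat\rho_J+h$. Put $v_0=v$, and suppose that $v_{j-1}$ is smooth on $\R^2$ and analytic in $\Omega$.

Apply Theorem \ref{step} with $\rho=\hat\rho_j$ to a smooth periodic extension of $v_{j-1}\circ\Pi_j^{-1}$ from $\Pi_j(\bar\Omega)$. For $V$ in the resulting sequence, set:
$$R=\Q(v_{j-1})+(\hat\rho_j\circ\Pi_j)T_j-\Q(V\circ\Pi_j).$$
By (a) and \eqref{polar}, $\cc R=0$ in $\Omega$. By (b), $R\rightharpoonup0$ along the sequence, so $\Psi(R)\to0$ uniformly. We can thus choose $v_j=V\circ\Pi_j$ and $\psi_j=\Psi(R)$, with $v_j-v_{j-1}$ and $\psi_j$ arbitrarily small on $\bar\Omega$, such that:
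\begin{equation}\label{add}
\Q(v_j)+\sym\nabla\psi_j=\Q(v_{j-1})+(\hat\rho_j\circ\Pi_j)T_j\quad\mbox{in }\Omega.
\end{equation}
For $j<J$, property (c) shows that $v_j$ is smooth on $\R^2$ and analytic in $\Omega$. So the induction continues.

Put $\tilde v=v_J\in W^{2,p}(\Omega)$ and $\tilde w=w+\sum_{j=0}^J\psi_j\in W^{1,p}(\Omega)$. By \eqref{deco}, \eqref{rough} and \eqref{add}, they solve \eqref{VK} in $\Omega$. In particular $\Det\nabla^2\tilde v=-\cc A$. By (c), $\tilde v$ is locally $\C^{m+2,\gamma}$, smooth, or analytic wherever $\cc A$ is locally $\C^{m,\gamma}$, smooth, or analytic. The regularity of $\tilde w$ follows from Lemma \ref{korn} (ii), since $\sym\nabla\tilde w=A-\Q(\tilde v)$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
We may assume that $v$ is a polynomial. Extend $f$ by zero and let $u$ be its Newtonian potential, so that $\Delta u=f$. The field $A=(c-u)\Id_2$ is continuous and $-\cc A=f$. For a large constant $c$, the pair $(v,0)$ satisfies \eqref{sub}. Now apply Theorem \ref{main} (ii) and the local regularity established above. \qed

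\medskip
\noindent{\bf Proof of Proposition \ref{sharp}.}
Assume $0\in\omega$ and let $A=\Id_2+|x_1|^\beta e_2\otimes e_2$. It is of class $\C^\beta$ and has the subsolution $(0,0)$.

Let $\beta<2$, and suppose that \eqref{VK} has a solution with $v\in\C^{1,\alpha}$. By \eqref{expand} we may subtract an affine map from $v$ and assume $\nabla v(0)=0$. Choose $\chi\in\C_c^\infty(D_1)$ with $\int|x_1|^\beta\partial_{11}\chi=1$. Testing $\cc\Q(v)=\cc A$ against $\chi(x/r)$ gives $r^\beta\leq Cr^{2\alpha}$ for all small $r$. So $\alpha\leq\beta/2$.

If $\beta>2$ is not an integer, then $\cc A=\beta(\beta-1)|x_1|^{\beta-2}$ lies in no better H\"older class than $\C^{\beta-2}$. So $v$ lies in no better class than $\C^\beta$.

By Tak\'a\v c's result \cite[Theorem 1.4]{Tak}, there is a bounded function $f$ on a square that is not a finite sum of Jacobian determinants of Lipschitz maps into $\R^2$. Since $\Det\nabla^2v=\sum_i\det\nabla(\nabla v^i)$, the field $A$ associated with $f$ in the previous proof admits no solution with $v\in W^{2,\infty}$.

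Finally, for $k=1$ every $\C^2$ solution of $\det\nabla^2v=1$ on a disc is convex or concave. Such functions cannot approximate $x_1x_2$, although $(x_1x_2,0)$ satisfies \eqref{sub} for $A=(c-|x|^2/4)\Id_2$ with $c$ large. \qed

\section{The stage construction}\label{s5}

This section uses K\"all\'en's iteration \cite{Kal}, the integration by parts of \cite{CHI2}, and the idea from \cite{IL2,CHIL} of reserving one component of $v$ for one direction of oscillation. We give the full argument, because the endpoint exponent needs the estimates in the form stated below.

Fix an integer $N\geq1$. For $\mu,\sigma\geq1$ and fields on $\R^2$, define:
\begin{gather*}
\|u\|_{[\mu]}=\max_{0\leq j\leq2N}\mu^{-j}\|\nabla^ju\|_0,\\
\mathcal N_\mu(v)=\max\big\{\|\nabla^2v^1\|_{[\mu]},\ \sigma^N\|\partial_{11}v^2\|_{[\mu]},\ \|\partial_{12}v^2\|_{[\mu]},\ \sigma^{-N}\|\partial_{22}v^2\|_{[\mu]}\big\}.
\end{gather*}

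\begin{proposition}\label{stage}
There are $\sigma_0$ and $C$, depending only on $N$, with the following property. Let $\sigma\geq\sigma_0$, $\mu\geq1$ and $\delta>0$. Let $v:\R^2\to\R^2$ and $\D:\R^2\to\R^{2\times2}_{\sym}$ be smooth, with:
\begin{equation}\label{hyp}
\|\D\|_{[\mu]}\leq\delta,\qquad\mathcal N_\mu(v)\leq\delta^{1/2}\mu.
\end{equation}
Put $\tilde\mu=\sigma^{N+3}\mu$. Then there are smooth $\varphi,\psi:\R^2\to\R^2$ such that, with $\tilde\D=\D+\langle\varphi,\nabla^2v\rangle-\Q(\varphi)-\sym\nabla\psi$:
\begin{gather}
\|\tilde\D\|_{[\tilde\mu]}\leq C\sigma^{-2N}\delta,\qquad\mathcal N_{\tilde\mu}(v+\varphi)\leq C\sigma^3\delta^{1/2}\mu,\label{st1}\\
\mu\|\varphi\|_0+\|\nabla\varphi\|_0+\tilde\mu^{-1}\|\nabla^2\varphi\|_0\leq C\delta^{1/2},\qquad|\psi(x)|\leq C\delta(1+|x|).\label{st2}
\end{gather}
\end{proposition}
\begin{proof}
{\bf 1. (Notation and two identities)} By homogeneity we may take $\delta=1$. Put:
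$$K=\sigma^N,\qquad\lambda_i=\sigma^{i+1}\mu\quad(i=0,1,2),\qquad\lambda_3=K\lambda_2=\tilde\mu.$$
We write $u=O(m;\lambda)$ if $\|\nabla^ju\|_0\leq C_jm\lambda^j$ for all $j\geq0$, with $C_j$ depending only on $j$ and $N$. We write $E\equiv F$ if $E-F=\sym\nabla\psi$ for a smooth $\psi$ with $|\psi|\leq C(1+|x|)$.

Let $\bar u$ be the mollification of $u$ at scale $1/\lambda_0$, by a fixed compactly supported kernel whose moments of orders $1,\ldots,2N$ vanish. Then:
\begin{equation}\label{moll}
\bar u=O(\|u\|_0;\lambda_0),\qquad\|u-\bar u\|_{[\lambda_0]}\leq CK^{-2}\|u\|_{[\mu]}.
\end{equation}

For $\theta=\lambda\langle\eta,x\rangle$, a corrugation $\phi=2a\lambda^{-1}\sin\theta$ and a symmetric matrix field $H$, direct calculation gives:
\begin{equation}\label{corr}
\begin{split}
&\Q(\phi)-\phi H=a^2\eta\otimes\eta+\frac{\nabla a\otimes\nabla a}{\lambda^2}+\sym\nabla\Big(\frac{a^2\sin2\theta}{2\lambda}\eta\Big)+\mathcal R,\\
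&\mathcal R=\sin2\theta\,\frac{a\sym(\nabla a\otimes\eta)}\lambda-\cos2\theta\,\frac{\nabla a\otimes\nabla a}{\lambda^2}-\sin\theta\,\frac{2aH}\lambda.
\end{split}
\end{equation}
If $\Gamma$ is a trigonometric polynomial of mean zero, $\Gamma_1$ is its primitive of mean zero, and $z$ is a vector field, then:
\begin{equation}\label{ibp}
\Gamma(\theta)\sym(z\otimes\eta)=\sym\nabla\big(\lambda^{-1}\Gamma_1(\theta)z\big)-\lambda^{-1}\Gamma_1(\theta)\sym\nabla z.
\end{equation}

{\bf 2. (The amplitudes)} Let $\eta_1=e_1+e_2$, $\eta_2=e_1-e_2$ and $\eta_3=e_2$. Let $L_i$ be the coordinate functionals of the basis $\{\eta_i\otimes\eta_i\}$. Choose a constant $C_0$ such that $C_0+L_i(\bar\D)\geq3$. Starting from $\mathcal E_0=0$, define for $m=1,\ldots,N$:
$$a_{i,m}=\big(C_0+L_i(\bar\D-\mathcal E_{m-1})\big)^{1/2},\qquad\mathcal E_m=\sum_{i=1}^2\lambda_i^{-2}\nabla a_{i,m}\otimes\nabla a_{i,m}.$$
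For large $\sigma_0$, induction gives:
$$a_{i,m}^2\geq2,\qquad a_{i,m}=O(1;\lambda_0),\qquad\mathcal E_m-\mathcal E_{m-1}=O(\sigma^{-2m};\lambda_0).$$
Indeed, $a_{i,m+1}-a_{i,m}=-L_i(\mathcal E_m-\mathcal E_{m-1})/(a_{i,m+1}+a_{i,m})$, and passing to $\mathcal E_{m+1}-\mathcal E_m$ gains the factor $(\lambda_0/\lambda_i)^2\leq\sigma^{-2}$. Constant symmetric matrices are symmetric gradients of linear maps. With $a_i=a_{i,N}$ we therefore have:
\begin{equation}\label{kallen}
\bar\D\equiv\sum_{i=1}^3a_i^2\eta_i\otimes\eta_i+\sum_{i=1}^2\lambda_i^{-2}\nabla a_i\otimes\nabla a_i+O(K^{-2};\lambda_0).
\end{equation}

{\bf 3. (The first component)} For $i=1,2$ let $\phi_i=2a_i\lambda_i^{-1}\sin(\lambda_i\langle\eta_i,x\rangle)$, and put $\varphi^1=\phi_1+\phi_2$. With $H_1=\nabla^2\bar v^1$ and $H_2=H_1+\nabla^2\phi_1$, identity \eqref{expand} gives:
$$\Q(\varphi^1)-\varphi^1\nabla^2\bar v^1\equiv\sum_{i=1}^2\big(\Q(\phi_i)-\phi_iH_i\big).$$
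Since $H_i=O(\lambda_{i-1};\lambda_{i-1})$, the remainder $\mathcal R$ in \eqref{corr} for $\phi_i$ is a sum of terms $\Gamma(\theta)S$ with $S=O(\sigma^{-1};\lambda_{i-1})$.

Every symmetric $S$ has the form $\sym(z\otimes\eta_i)+b\,e_2\otimes e_2$, with $z$ and $b$ linear in $S$. Applying \eqref{ibp} to the first summand produces a new term $\Gamma_1(\theta)S'$, smaller by the factor $\lambda_{i-1}/\lambda_i=\sigma^{-1}$. After $2N$ repetitions we get:
\begin{equation}\label{first}
\Q(\varphi^1)-\varphi^1\nabla^2\bar v^1\equiv\sum_{i=1}^2\Big(a_i^2\eta_i\otimes\eta_i+\frac{\nabla a_i\otimes\nabla a_i}{\lambda_i^2}\Big)+b\,e_2\otimes e_2+O(K^{-2};\lambda_2),
\end{equation}
where now $b=O(\sigma^{-1};\lambda_2)$.

\smallskip
{\bf 4. (The second component)} For large $\sigma_0$, the function $a=(a_3^2-b)^{1/2}$ satisfies $a\geq1$ and $a=O(1;\lambda_2)$. Put $\varphi^2=2a\lambda_3^{-1}\sin(\lambda_3x_2)$ and use \eqref{corr} with $H=\nabla^2\bar v^2$. By \eqref{hyp}, each term $\Gamma(\theta)S$ of $\mathcal R$ satisfies:
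$$S_{11}=O(K^{-2};\lambda_2),\qquad S_{12}=O(K^{-1};\lambda_2),\qquad S_{22}=O(1;\lambda_2).$$
Write $S=S_{11}e_1\otimes e_1+\sym(z\otimes e_2)$ with $z=(2S_{12},S_{22})$, and apply \eqref{ibp}. The new coefficient $S'=-\lambda_3^{-1}\sym\nabla z$ is $O(K^{-1};\lambda_2)$, and $S'_{11}=O(K^{-2};\lambda_2)$. One more application gives $\mathcal R\equiv O(K^{-2};\lambda_3)$. Since also $\lambda_3^{-2}\nabla a\otimes\nabla a=O(K^{-2};\lambda_2)$, we obtain:
\begin{equation}\label{second}
\Q(\varphi^2)-\varphi^2\nabla^2\bar v^2\equiv(a_3^2-b)\,e_2\otimes e_2+O(K^{-2};\lambda_3).
\end{equation}

{\bf 5. (The bounds)} By \eqref{kallen}, \eqref{first} and \eqref{second}, there is $\psi$ as in \eqref{st2} with:
$$\tilde\D=(\D-\bar\D)+\langle\varphi,\nabla^2(v-\bar v)\rangle+O(K^{-2};\tilde\mu).$$
We have $\|\varphi^1\|_{[\tilde\mu]}\leq C/\mu$ and $\|\varphi^2\|_{[\tilde\mu]}\leq C/(K\mu)$. So \eqref{hyp} and \eqref{moll} give the first bound in \eqref{st1}. Further:
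$$\nabla^2\varphi^1,\quad K\partial_{11}\varphi^2,\quad\partial_{12}\varphi^2,\quad K^{-1}\partial_{22}\varphi^2\qquad\mbox{are all }O(\lambda_2;\tilde\mu).$$
As $\lambda_2=\sigma^3\mu$, the second bound follows. The bounds on $\varphi$ in \eqref{st2} are immediate from its definition.
\end{proof}

\section{The Nash-Kuiper scheme and a proof of Theorem \ref{main} (i)}\label{s6}

{\bf 1. (The parameters)} Put $\alpha=\beta/2$ and choose $N$ with $\alpha<N/(N+3)$. Let $C$ be the constant in \eqref{st1}. We can fix $\sigma\geq\sigma_0$ so large that $b=\sigma^{N+3}>1$ satisfies:
\begin{equation}\label{par}
C\sigma^{-2N}\leq\tfrac12b^{-2\alpha},\qquad C\sigma^3\leq b^{1-\alpha}.
\end{equation}
From now on, constants may depend on $b$. Set $\mu_q=b^q\mu_0$ and $\delta_q=b^{-2\alpha q}\delta_0$. We choose $\delta_0$ first, small in terms of $\epsilon$ and $\omega$. The frequency $\mu_0$ is chosen last.

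We may assume that $A$ has compact support. Let $A_0$ be a mollification of $A$, and put $E=A-A_0$. Let $E_q$ be the mollification of $E$ at scale $1/\mu_q$, by a fixed radial kernel. Since $\beta<2$, Taylor's formula gives:
\begin{equation}\label{Eq}
\|E_0\|_{[\mu_0]}\leq C\|E\|_0,\qquad\|E_{q+1}-E_q\|_{[\mu_{q+1}]}\leq C\mu_q^{-\beta}\|E\|_{\C^\beta}.
\end{equation}
Choose $A_0$ so close to $A$ that the first bound is at most $\delta_0$, and that \eqref{sub} holds for $A_0$.

By part (iii), there is a smooth solution $(v_0,w_0)$ of \eqref{VK} with datum $A_0$ near $\bar\omega$, within $\epsilon/2$ of $(v,w)$. We extend $v_0$ with compact support. Only its first two components will change, so we suppress the others. The sequences $\mu_q^{-\beta}$ and $\delta_q$ have the same ratio. For all large $\mu_0$, the second bound in \eqref{Eq} is therefore at most $\delta_{q+1}/2$ for every $q$. For large $\mu_0$ we also have $\mathcal N_{\mu_0}(v_0)\leq\delta_0^{1/2}\mu_0$.

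\smallskip
{\bf 2. (The iteration)} Starting from $u_0=0$, we construct smooth fields $v_q,u_q$ on $\R^2$ such that \eqref{hyp} holds with $\delta_q$, $\mu_q$ for $v_q$ and:
$$\D_q\doteq E_q+\Q(v_0)-\Q(v_q)-\sym\nabla u_q.$$
Step 1 covers $q=0$. Given $v_q$ and $u_q$, take $\varphi_q,\psi_q$ from Proposition \ref{stage} and set:
$$v_{q+1}=v_q+\varphi_q,\qquad u_{q+1}=u_q-(\nabla v_q)^T\varphi_q+\psi_q.$$
By \eqref{expand}, $\D_{q+1}=\tilde\D_q+E_{q+1}-E_q$. Hence \eqref{st1}, \eqref{par} and \eqref{Eq} give \eqref{hyp} at $q+1$.

\smallskip
{\bf 3. (The limit)} By \eqref{st2}, $v_q$ converges in $\C^1$ to a field $\tilde v$. For $r=|x-x'|>0$, we split the following sum at $\mu_q\approx1/r$:
$$\sum_q|\nabla\varphi_q(x)-\nabla\varphi_q(x')|\leq C\delta_0^{1/2}\mu_0^\alpha\sum_q\mu_q^{-\alpha}\min\{1,\mu_qr\}\leq C\delta_0^{1/2}\mu_0^\alpha\,r^\alpha.$$
Both parts are geometric series, because $0<\alpha<1$. Thus $\tilde v\in\C^{1,\alpha}$.

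The fields $u_q$ converge locally uniformly to some $u$. On $\bar\omega$ we have:
$$|\tilde v-v_0|+|u|\leq C\delta_0+C\delta_0^{1/2}\mu_0^{-1}\big(1+\delta_0^{1/2}+\|\nabla v_0\|_0\big)\leq\epsilon/2,$$
by the choice of $\delta_0$ and then of $\mu_0$. Since $\D_q\to0$ and $E_q\to E$ uniformly, $\tilde v$ and $\tilde w=w_0+u$ solve \eqref{VK} near $\bar\omega$ in the sense of distributions. Finally, $\sym\nabla\tilde w=A-\Q(\tilde v)\in\C^{0,\alpha}$, so $\tilde w\in\C^{1,\alpha}$ by Lemma \ref{korn} (ii). \qed

\end{document}
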